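\documentclass[a4paper,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\uv}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\mv}{\mathbf{m}}
\newcommand{\E}{\mathbf{e}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\title{Multi-dimensional stability of planar shocks of every amplitude\\ for the viscous shallow water equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every planar viscous shock of the viscous shallow water equations is time-asymptotically stable under small localized perturbations in $\R^d$, $d\ge2$. These are the isentropic Navier-Stokes equations with pressure $a\rho^2$ and viscous term $\mu\dv(\rho\nabla\uv)$. The shock strength is arbitrary, and neither a zero-mass condition nor a spectral condition is assumed. The main step is an analytic proof of the uniform Evans condition. It rests on a weighted energy identity for the derivatives of an adjoint eigenfunction, valid at all frequencies, together with Kato's inequality for the adjoint vorticity.
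\end{abstract}

\section{Introduction}

In $d\ge2$ space dimensions, consider the compressible isentropic Navier-Stokes (NS) equations with constant kinematic viscosity and quadratic pressure,
\begin{equation}\label{NS}
\begin{cases}
\p_t\rho+\dv\mv=0,\\
\p_t\mv+\dv(\rho\uv\otimes\uv)+\nabla p(\rho)=\mu\dv(\rho\nabla\uv),
\end{cases}\qquad x\in\R^d,\ t>0.
\end{equation}
Here $\rho>0$ is the density, $\uv$ is the velocity, $\mv=\rho\uv$, $p(\rho)=a\rho^2$, and $a,\mu$ are positive constants. For $d=2$ this is the viscous shallow water system, in which $\rho$ is the depth of the fluid; see \cite{Lions,BD,WX}.

For $\mu=0$, a planar shock with speed $\sigma$ joins two states $(\rho_\pm,u_\pm\E_1)$ that obey the Rankine-Hugoniot conditions
\begin{equation}\label{RH}
\rho_-(u_--\sigma)=\rho_+(u_+-\sigma),\qquad
\rho_-(u_--\sigma)^2+p(\rho_-)=\rho_+(u_+-\sigma)^2+p(\rho_+).
\end{equation}
Up to a reflection, the Lax entropy condition is
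\begin{equation}\label{Lax}
u_--\sigma>c_-,\qquad 0<u_+-\sigma<c_+,\qquad\text{where } c_\pm=\sqrt{p'(\rho_\pm)}.
\end{equation}
The ratio $\rho_+/\rho_-$ can be any number in $(1,\infty)$. For $\mu>0$ the two states are joined by a smooth traveling wave $(\rho^s,\mv^s)(x_1-\sigma t)$, the planar viscous shock. We study \eqref{NS} with initial data $(\rho_0,\mv_0)$ close to this wave.

\medskip

In one dimension, the stability theory of viscous shocks began with \cite{IO} for scalar laws and with \cite{MN,G} for systems, where the energy method is applied to the anti-derivative of the perturbation. For large shocks of general systems, nonlinear stability was reduced to a spectral condition in \cite{MZ}. For isentropic gases the restriction on the amplitude was removed in \cite{MW,VY,HH}, and \cite{HY} admitted periodic perturbations. Recently, \cite{Hum} proved the spectral stability of sufficiently strong shocks in a heat-conducting ideal gas.

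In several dimensions, inviscid shocks of polytropic gases are stable whatever their strength \cite{Majda}. Viscous shocks of scalar laws are treated in \cite{GM,HZ}. For viscous systems, the works \cite{ZS,Z,N} derive nonlinear stability from a spectral hypothesis, the uniform Evans condition. Spectral stability was proved for weak shocks with artificial viscosity in \cite{FS}. For the isentropic NS equations in $\R\times\mathbb T^2$, weak shocks were shown to be stable by energy methods in \cite{WW} and \cite{Yuan}; the latter allows oscillations at spatial infinity and determines the final shock location. See also \cite{HX} for the heat-conducting system in $\R^3$, and \cite{CCVW} for inviscid limits to weak shocks, with shallow water as the main example.

Whether the inviscid result survives viscosity at all amplitudes is the question of Humpherys, Lyng and Zumbrun \cite{HLZ}, who gave numerical evidence that it does for monatomic and diatomic gases. To our knowledge, no proof covering all amplitudes has been given for any multi-dimensional system of viscous gas dynamics.

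\medskip

This paper gives such a proof for \eqref{NS}. We verify the uniform Evans condition for every shock, and then apply \cite{Z,N}. There are three difficulties.
\begin{itemize}
\item[i)] Compression gives a term of the wrong sign in the $L^2$-energy. In \cite{Yuan}, which was our starting point, it is removed by an anti-derivative for the transverse mean and by the Poincar\'e inequality for the other modes. The second step needs a shock that is weak compared with the lowest transverse frequency. We pass instead to the adjoint problem, where the counterpart of integration is differentiation. This is available at every frequency.
\item[ii)] There is no small parameter. We use two weights, the drop of velocity and the rise of pressure along the profile, whose difference is the viscous stress. They lead to an exact identity whose coefficients do not involve the time frequency. Its one-dimensional part is a weighted dual form of the estimate in \cite{VY,HH}. Giving different weights to normal and tangential derivatives goes back to Blokhin's energy integrals for inviscid shocks; see \cite{BT}.
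\item[iii)] A corrugated shock generates vorticity, and this leaves one derivative uncontrolled. We recover it from a pointwise bound for the adjoint vorticity, obtained by Kato's inequality \cite{Kato}. The gain exceeds the loss at every amplitude.
\end{itemize}

\textbf{Outline of the paper.} Section \ref{S2} states the Evans condition and the main result, and Section \ref{S3} collects preliminary lemmas. The adjoint problem is set up in Section \ref{S4} and estimated in Section \ref{S5}. Section \ref{S6} treats the limit of zero frequency, and Section \ref{S7} completes the proof.

\medskip

\textbf{Notations.} For functions of $x_1$ alone we write $x$ for $x_1$, a prime for $d/dx$, and $\int$ for $\int_\R dx$. For complex numbers we set $f\cdot g:=\re(\bar fg)$. Thus $f\cdot(\lambda f)=\re\lambda\,|f|^2$ and $f\cdot(ikg)=-(ikf)\cdot g$ for real $k$. Jumps are written $[f]=f_+-f_-$.

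\section{Evans condition and main result}\label{S2}

We move to the frame of the shock, and take $\rho_-$, $u_--\sigma$ and $\mu/(u_--\sigma)$ as the units of density, velocity and length. Then \eqref{RH} and \eqref{Lax} become
\begin{equation}\label{normal}
\sigma=0,\quad \mu=\rho_-=u_-=1,\quad u_+=\frac1{\rho_+}=\e\in(0,1),\quad
p(\rho)=\kappa\rho^2,\quad \kappa=\frac{\e^2}{1+\e}.
\end{equation}
Weak shocks have $\e$ near $1$, and strong shocks have $\e$ near $0$. In the linear analysis, $\rho(x)$, $u(x)=1/\rho(x)$ and $p(x)=\kappa\rho(x)^2$ denote the density, normal velocity and pressure of the profile.

A perturbation $e^{\lambda t+i\xi\cdot(x_2,\dots,x_d)}(\varrho,\vv)(x_1)$ of the density and velocity solves the linearized equations when
\begin{equation}\label{lin}
\begin{cases}
\lambda\varrho+(u\varrho)'+\dv_\xi(\rho\vv)=0,\\
(\lambda+|\xi|^2)\rho\vv+\vv'-(\rho\vv')'+\nabla_\xi(2\kappa\rho\varrho)+\big((\rho v_1+u\varrho)u'-(u'\varrho)'\big)\E_1=0,
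\end{cases}
\end{equation}
where $\nabla_\xi=(d/dx,i\xi)$. Since $u,\rho>0$, this is a first-order system
\begin{equation}\label{first}
W'=\mathbb A(x;\xi,\lambda)W,\qquad W=(\varrho,\vv,\vv')\in\mathbb C^{2d+1}.
\end{equation}
Let $\mathcal P=\{(\xi,\lambda)\ne(0,0):\ \xi\in\R^{d-1},\ \re\lambda\ge0\}$. We recall the following construction from \cite{Z}, whose structural hypotheses are checked in Section \ref{S7}. On $\mathcal P$ the matrices $\mathbb A(\pm\infty)$ have no imaginary eigenvalue. The spaces $\mathcal E_\pm$ of values $W(0)$ of solutions decaying at $\pm\infty$ have dimensions that add up to $2d+1$. The Evans function is $D(\xi,\lambda)=\det(\mathcal E_-,\mathcal E_+)$, computed with bases that are continuous in polar coordinates down to radius zero. The \emph{uniform Evans condition} is
\begin{itemize}
\item[(D)] $D$ has no zero in $\mathcal P$, and vanishes exactly to first order at the origin along every ray of $\mathcal P$.
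\end{itemize}

\begin{Thm}\label{Thm}
Let $d\ge2$ and $a,\mu>0$, and assume \eqref{RH} and \eqref{Lax}. Then the following hold for the planar viscous shock $(\rho^s,\mv^s)$ of \eqref{NS}.
\begin{itemize}
\item[1)] It satisfies the uniform Evans condition {\rm(D)}.
\item[2)] For each integer $l\ge\lfloor(d-1)/2\rfloor+4$ there exist $\eta_0,C>0$ such that, if
\[
\eta:=\norm{(\rho_0,\mv_0)-(\rho^s,\mv^s)}_{L^1\cap H^l(\R^d)}\le\eta_0,
\]
then \eqref{NS} has a unique global solution with data $(\rho_0,\mv_0)$, and for all $t\ge0$ and $2\le r\le\infty$,
\begin{equation}\label{decay}
\begin{aligned}
\norm{(\rho,\mv)(x,t)-(\rho^s,\mv^s)(x_1-\sigma t)}_{L^r(\R^d)}&\le C\eta(1+t)^{-\frac{d-1}2(1-\frac1r)},\\
\norm{(\rho,\mv)(x,t)-(\rho^s,\mv^s)(x_1-\sigma t)}_{H^l(\R^d)}&\le C\eta(1+t)^{-\frac{d-1}4}.
\end{aligned}
\end{equation}
\end{itemize}
\end{Thm}

\begin{Rem}
For $d=2$, the theorem says that viscous bores are stable at every upstream Froude number greater than one. The constants $\eta_0$ and $C$ depend on the shock.
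\end{Rem}

\begin{Rem}
Part 1) covers all transverse frequencies. So in a periodic duct of any cross-section, no non-planar mode is unstable or neutral, and cellular bifurcations of the kind described in \cite{Zcell} cannot start from a planar shock of \eqref{NS}. The uniform Evans condition is also the spectral hypothesis under which \cite{GMWZ} justifies the inviscid limit for curved shocks.
\end{Rem}

\begin{Rem}
The proof uses both constitutive laws in \eqref{NS}. It does not cover other pressure laws, the symmetric stress $\rho(\nabla\uv+\nabla\uv^T)$, or the constant viscosities of \cite{WW,Yuan}. Nor do we treat the non-decaying perturbations of \cite{Yuan}.
\end{Rem}

\section{Preliminaries}\label{S3}

Along the profile we define
\begin{equation}\label{weights}
\chi:=1-u,\qquad q:=p-\kappa=p(1-u^2),\qquad w:=\chi-q,\qquad \theta:=\frac q\chi=p(1+u).
\end{equation}

\begin{Lem}\label{Lem-profile}
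The profile exists, is unique up to translation, and converges exponentially at both ends. It satisfies $\e<u<1$, $w=\chi(1-\theta)>0$, and
\begin{gather}
u'=-uw,\quad \rho'=\rho w,\quad \chi'=uw,\quad p'=q'=2pw,\quad w'=w(u-2p),\label{der}\\
0<\theta<\frac\e u<1,\qquad \frac\theta2\le p\le\theta,\qquad 0<q\le\min\{p,\chi\},\qquad p_+-p\le1-\theta.\label{bounds}
\end{gather}
\end{Lem}

\begin{proof}
Integrating the steady equations once gives $\rho u=1$ and
\begin{equation}\label{ode}
\rho u'=u-1+p-\kappa=-w,\qquad \rho u_j'=u_j\quad(2\le j\le d).
\end{equation}
The tangential velocities $u_j$ are bounded only if they vanish. As a function of $u>0$, $\theta=\kappa(1+u)/u^2$ has negative derivative and equals $1$ at $u=\e$. Hence $w$ is positive on $(\e,1)$ and has simple zeros at both endpoints. This gives the profile and \eqref{der}. Next, $u\theta=\kappa(1+1/u)<\kappa(1+1/\e)=\e$. Since $q_+=1-\e$, it follows that $p_+-p=1-\e-\theta\chi\le1-\theta$. The other bounds are immediate from \eqref{weights}.
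\end{proof}

\begin{Lem}\label{Lem-Kato}
Let $\re\Lambda\ge0$ and $F\in L^1(\R)$. Suppose that $\omega\in C^2(\R)$ solves $(\rho\omega')'+\omega'=\Lambda\rho\omega+F$, and that $\omega,\omega'\to0$ at $+\infty$. Then
\[
|\omega(x)|\le\rho(x)|\omega'(x)|+\int_x^\infty|F|\qquad\text{for all }x\in\R.
\]
\end{Lem}

\begin{proof}
Following \cite{Kato}, let $f=(|\omega|^2+\alpha^2)^{1/2}$ with $\alpha>0$. Then $|f'|\le|\omega'|$ and
\[
(\rho f'+f)'=\frac{\omega\cdot(\Lambda\rho\omega+F)}f+\rho\,\frac{|\omega'|^2-(f')^2}f\ge-|F|.
\]
Integration over $(x,\infty)$ gives $\rho f'+f\le\alpha+\int_x^\infty|F|$. Now let $\alpha\to0$.
\end{proof}

\begin{Lem}\label{Lem-Hardy}
For every bounded measurable $F\ge0$,
\[
\int pq^3\Big(\int_x^\infty Fp'\Big)^2\le\frac13\int pq^3wF^2.
\]
\end{Lem}

\begin{proof}
By the Cauchy-Schwarz inequality and \eqref{bounds}, the square on the left is at most $(1-\theta)\int_x^\infty F^2p'$. Also $pq^3(1-\theta)=pq^2\theta w\le\frac16(q^3)'$. By Fubini's theorem, the left side is at most $\frac16\int q^3F^2p'$, and $p'=2pw$.
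\end{proof}

We next quote two results on a standing Lax shock profile of a smooth system
$\p_tU+\sum_j\p_jF^j(U)=\sum_{j,n}\p_j(B^{jn}(U)\p_nU)$ in $\R^d$, $d\ge2$. The following hypotheses are a special case of (A1)--(A3) and (H0)--(H5) in \cite{N}.
\begin{itemize}
\item[(S1)] The first block row of $B^{jn}$ vanishes, and its lower right block is uniformly elliptic. After a triangular change of unknowns the system takes the form $A^0\p_tV+\sum A^j\p_jV=\sum\p_j(\tilde B^{jn}\p_nV)$. Here all $A^j$ are symmetric, $A^0$ is block diagonal and positive definite, and $\tilde B^{jn}=\operatorname{diag}(0,\tilde b^{jn})$ with $\tilde b^{jn}$ uniformly elliptic.
\item[(S2)] At $U_\pm$ and for $\zeta\in\R^d\setminus\{0\}$, no eigenvector of $\sum\zeta_jdF^j$ lies in the kernel of $\sum\zeta_j\zeta_nB^{jn}$.
\item[(S3)] Along the profile, the eigenvalues of the upper left block of $A^1$ are nonzero, of one sign and of constant multiplicity. The matrices $dF^1(U_\pm)$ are invertible.
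\item[(S4)] The system is rotationally invariant, and the eigenvalues of $\sum\zeta_jdF^j(U_\pm)$ have constant multiplicity for $\zeta\ne0$.
\item[(S5)] The profile is unique up to translation.
\end{itemize}

\begin{Lem}[\cite{ZS,Z,N}]\label{Lem-known}
Assume {\rm(S1)--(S5)}.
\begin{itemize}
\item[a)] Along every ray of $\mathcal P$, $D(\xi,\lambda)=\gamma\Delta(\xi,\lambda)+o(|\xi|+|\lambda|)$ at the origin. Here $\Delta$ is the Lopatinski determinant of the inviscid shock, which is homogeneous of degree one, and $\gamma\ne0$ if the profile is a transversal connection of the traveling wave equation.
\item[b)] If {\rm(D)} holds, then the profile is nonlinearly stable in the sense of part 2) of Theorem \ref{Thm}, with the rates \eqref{decay}.
\end{itemize}
\end{Lem}

Part a) is due to \cite{ZS}, and to \cite{Z} for partially parabolic systems. Part b) is \cite[Theorem 5.5]{Z}, in the form given in \cite{N} for systems satisfying (H5).

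\section{Reformulated problem}\label{S4}

Fix $(\xi,\lambda)\in\mathcal P$. By rotation we may assume $\xi=(-k,0,\dots,0)$ with $k\in\R$. Set
\[
\Lambda:=\lambda+k^2,\qquad \nu:=\re\lambda\ge0.
\]
Multiply the equations \eqref{lin} by $\phi$ and $\psi=(\psi_1,\dots,\psi_d)$, without complex conjugation, and integrate by parts. With \eqref{der}, this gives the adjoint system
\begin{align}
\Lambda\psi_1-(u+w)\psi_1'-\psi_1''&=\phi'+uw\psi_1,\label{A1}\\
\Lambda\psi_2-(u+w)\psi_2'-\psi_2''&=ik\phi,\label{A2}\\
\lambda\rho\phi-\phi'&=2p(\psi_1'+ik\psi_2)+w(\psi_1'+u\psi_1),\label{A3}\\
\Lambda\psi_j-(u+w)\psi_j'-\psi_j''&=0\qquad(3\le j\le d).\label{A4}
\end{align}
We call a solution \emph{decaying} if it tends to zero exponentially at $\pm\infty$, together with its derivatives.

\begin{Lem}\label{Lem-dual}
If $D(\xi,\lambda)=0$, then \eqref{A1}--\eqref{A4} has a nonzero decaying solution.
\end{Lem}

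\begin{proof}
In this case $\mathcal E_-+\mathcal E_+$ is a proper subspace, so a nonzero covector annihilates it. Let $Y=(Y_1,Y_2,Y_3)$ solve $Y'=-\mathbb A^TY$ with this covector as its value at $x=0$. Since \eqref{first} has exponential dichotomies on both half-lines, $Y$ decays exponentially at both ends.

Let $\mathcal L(\varrho,\vv)$ be the left side of \eqref{lin}, and let $P(x)$ be the coefficient matrix of $(\varrho',\vv'')$ in it. This matrix is triangular with diagonal entries $u$ and $-\rho$, so it has a bounded inverse. For any test functions $(\varrho,\vv)$ and $W=(\varrho,\vv,\vv')$, the middle block of $W'-\mathbb AW$ is zero, and the other two blocks form $P^{-1}\mathcal L(\varrho,\vv)$. As $\int Y^T(W'-\mathbb AW)=0$, the function $(\phi,\psi)=P^{-T}(Y_1,Y_3)$ solves the adjoint system. If it vanished identically, the last block of the equation for $Y$ would give $Y_2=0$, and so $Y=0$.
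\end{proof}

The estimate will be carried out on derivatives of $\psi$. We write
\begin{equation}\label{unk1}
y:=\psi_1',\qquad h:=ik\psi_1,\qquad s:=\psi_2',\qquad \delta:=y+ik\psi_2,\qquad \omega:=s-h.
\end{equation}
Thus $\delta$ and $\omega$ are the divergence and vorticity of $\psi$, and $h'=iky$. We also set
\begin{equation}\label{unk2}
\begin{gathered}
b:=\Lambda\psi_1-uy,\qquad X:=(\lambda\rho+w)y-y',\qquad N:=p(y+\delta),\\
\Phi:=b+X+N,\qquad z:=\omega'+ws.
\end{gathered}
\end{equation}

\begin{Lem}\label{Lem-eq}
Every solution of \eqref{A1}--\eqref{A3} satisfies
\begin{gather}
b'=uX+k^2y,\qquad \Phi'=\lambda\rho b+k^2w\psi_1-ikps,\label{e1}\\
u\delta'=\Lambda\delta+u(wy-X)+k^2\phi-ikz,\label{e2}\\
(\rho\omega')'+\omega'=\Lambda\rho\omega+w(2p\rho s+h),\label{e3}\\
s'=z+h'-ws,\qquad z'=\Lambda\omega-uz+2uws+w(h'+uh).\label{e4}
\end{gather}
\end{Lem}

\begin{proof}
The formulas for $b'$ and $s'$ follow from the definitions. Equations \eqref{A1} and \eqref{A3} give
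\begin{equation}\label{b}
b=\phi'+y'+wy+uw\psi_1,\qquad b+2p\delta=\lambda\rho\phi+y'.
\end{equation}
Hence $\Phi+ikp\psi_2=\lambda\rho(\phi+y)+wy$. By \eqref{der} and \eqref{b}, the derivative of the right side is
\[
\lambda\rho(b-uw\psi_1)+w(b+2p\delta)+w(u-2p)y=\lambda\rho b+k^2w\psi_1+ikp'\psi_2.
\]
This proves \eqref{e1}. Multiplying \eqref{A2} by $ik$ gives $u(\delta-y)'=\Lambda(\delta-y)+k^2\phi-ikz+k^2y$. Adding $uy'=\lambda y+u(wy-X)$ yields \eqref{e2}. Next, differentiate \eqref{A2}, subtract $ik$ times \eqref{A1}, and use $(u+w)'=-2pw$. The result is
\[
\omega''+(u+w)\omega'=\Lambda\omega+w(2ps+uh),
\]
which is \eqref{e3}. Inserting it in $z'=\omega''+w(u-2p)s+w(\omega'+h')$ gives \eqref{e4}.
\end{proof}

\begin{Prop}[A priori estimate]\label{Prop}
Let $0<\e<1$, $k\in\R$ and $\re\lambda\ge0$. Every decaying solution of \eqref{A1}--\eqref{A3} satisfies
\begin{equation}\label{apriori}
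\int w\big(upq|\delta|^2+c_\e\chi\sqrt u\,|h|^2\big)\le0,
\qquad\text{where } c_\e=\frac{\kappa(1-\e)}{16\sqrt\e\,(2+\sqrt\e)}>0.
\end{equation}
\end{Prop}

\section{A priori estimates}\label{S5}

In this section we prove Proposition \ref{Prop}, and its hypotheses are in force throughout. Define $G:=pq+\frac12w^2$ and $H:=H_1+H_2+H_3+H_4$, where
\begin{equation}\label{H}
\begin{aligned}
H_1&=\chi\big(b\cdot\Phi-\tfrac12|b|^2+\tfrac12|h'|^2\big),&
H_2&=\chi p\big(s\cdot z+\tfrac12(u-w)|s|^2\big),\\
H_3&=\tfrac12upq|\delta|^2+\tfrac14q|k\phi|^2,&
H_4&=\tfrac12uG|y|^2.
\end{aligned}
\end{equation}
The next identity is a direct computation from Lemma \ref{Lem-eq}, written out in Appendix \ref{App}.

\begin{Lem}\label{Lem-id}
We have $H'=\nu E+Q_1+Q_2$, where
\begin{align*}
E={}&\chi\big(\rho|b|^2+\rho|h'|^2+w|h|^2+p|s|^2\big)+pq|\delta|^2+\tfrac12\rho q|k\phi|^2+G|y|^2\ge0,\\[1mm]
Q_1={}&\tfrac12uw|\Phi|^2+u\big(q+\tfrac12w\big)|X|^2-\tfrac12uw^2X\cdot y+\tfrac12uwp\big(p|\delta-y|^2+q|\delta+y|^2\big)\\
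&+uw\big(pq+\tfrac12w(u-2p)+\tfrac14w^2\big)|y|^2+\chi w\big(|kh|^2-u\,h\cdot h'\big),\\[1mm]
Q_2={}&\big(\chi p+\chi w+\tfrac12uw\big)|h'|^2+\chi p\big(|z|^2+z\cdot h'+|ks|^2\big)\\
&+pq|k\delta|^2+p\,(ik\delta)\cdot(qz+\chi h')+\tfrac12pw|k\phi|^2-\tfrac12qw\,(ik\phi)\cdot(h'+uh)\\
&+puw\,s\cdot(z+\chi h)+pw\big(\tfrac12u(1+q)+\chi p\big)|s|^2.
\end{align*}
\end{Lem}

We first show that $Q_1$ is nonnegative, with room for an additional term.

\begin{Lem}\label{Lem-Q1}
If a function $g$ satisfies $0\le g\le\chi uw$, then $Q_1+2g\,h\cdot h'\ge uwpq|\delta|^2$.
\end{Lem}

\begin{proof}
We have $|X|^2-wX\cdot y\ge-\frac14w^2|y|^2$. Since $p\ge q$, we also have $p|\delta-y|^2+q|\delta+y|^2\ge2q(|\delta|^2+|y|^2)$. Finally, $|2g-\chi uw|\le\chi uw$ and $|h||h'|=|kh||y|$. Therefore
\[
Q_1+2g\,h\cdot h'\ge uwpq|\delta|^2+\chi w\big(uB|y|^2+|kh|^2-u|kh||y|\big),
\]
where
\[
B=\frac1\chi\Big(2pq+\frac w2(u-2p)+\frac{w^2}8\Big)=p(3\theta-1)+\frac u2(1-\theta)+\frac\chi8(1-\theta)^2.
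\]
It suffices to prove $B\ge u/4$. If $\theta\le1/3$, then $p\le\theta$ and $u+\chi=1$ give
\[
B-\frac u4\ge u\Big(3\big(\theta-\tfrac14\big)^2+\tfrac1{16}\Big)+\frac\chi8(5\theta-1)^2\ge0.
\]
If $\theta\ge1/3$, then $p\ge\theta/2\ge1/6$ and $1-2\theta\ge-\frac12(3\theta-1)$. So $B-\frac u4\ge(3\theta-1)(p-\frac18)\ge0$.
\end{proof}

To estimate $Q_2$, put $S:=\rho s$ and $Z:=\rho z$. Then
\begin{equation}\label{SZ}
\omega=uS-h,\qquad \rho\omega'=Z-wS.
\end{equation}

\begin{Lem}\label{Lem-Q2}
We have $Q_2\ge\kappa Q_3$, where
\[
Q_3=\big(\tfrac23q+\tfrac5{12}w\big)|Z|^2+\chi w\big(\tfrac12u(1+\theta)+p\big)|S|^2+\chi w\,S\cdot h-\tfrac3{20}w(1-u^2)^2|h|^2.
\]
\end{Lem}

\begin{proof}
Minimize over $ik\delta$ and $ik\phi$, and use $|h'+uh|^2\le6|h'|^2+\frac65u^2|h|^2$. The second line of $Q_2$ is then at least
\[
-\frac p{4q}|qz+\chi h'|^2-\frac{q^2w}p\Big(\frac34|h'|^2+\frac3{20}u^2|h|^2\Big).
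\]
By \eqref{weights}, $p\chi^2/q=p\chi+w/(1+u)\le p\chi+w$, and $q^2/p\le\chi$. So the total coefficient of $|h'|^2$ is at least
\[
\tfrac34\chi p+w\big(\chi+\tfrac12u-\tfrac14-\tfrac34\chi\big)=\tfrac34\chi p+\tfrac14uw.
\]
The terms in $z$ and $h'$ alone are therefore bounded below by
\[
p\Big(\big(\chi-\tfrac14q\big)|z|^2+\tfrac12\chi\,z\cdot h'+\tfrac34\chi|h'|^2\Big)
\ge p\big(\tfrac{11}{12}\chi-\tfrac14q\big)|z|^2=p\big(\tfrac23q+\tfrac{11}{12}w\big)|z|^2.
\]
Now drop $\chi p|ks|^2$, and use $u\,s\cdot z\ge-\frac12|z|^2-\frac12u^2|s|^2$. The lemma follows because $1+q-u=\chi(1+\theta)$, $p=\kappa\rho^2$ and $q^2u^2/p=\kappa(1-u^2)^2$.
\end{proof}

The form $Q_3$ contains no positive multiple of $|h|^2$. The vorticity equation supplies one after integration.

\begin{Lem}\label{Lem-Q3}
Let $\tau:=\sqrt\e$ and $M:=\dfrac{(1+\tau)(3+\tau)}{16\tau^2}$. Then
\[
\int Q_3\ge\int\Big(\big(\tfrac14\rho q^2\big)'-M\chi\sqrt u\,w\Big)|h|^2.
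\]
\end{Lem}

\begin{proof}
By \eqref{der}, $(\frac14\rho q^2)'=\frac14\rho wq(q+4p)$. With \eqref{SZ} this gives
\begin{equation}\label{null}
\big(\tfrac14\rho q^2|\omega|^2\big)'=\tfrac12q^2\,\omega\cdot Z+\tfrac14uwq(4p-q)|S|^2-2pqw\,S\cdot h+\big(\tfrac14\rho q^2\big)'|h|^2.
\end{equation}
The integral of \eqref{null} is zero, so we may add it to $Q_3$. We then discard its second term, which is nonnegative.

We treat the terms containing $Z$ first. Lemma \ref{Lem-Kato}, applied to \eqref{e3}, gives
\[
|\omega|\le|Z|+T,\qquad T:=w|S|+\int_x^\infty|S|\,p'+\int_x^\infty\frac{|h|}{2p}\,p'.
\]
Since $q\le1-u$, both $\frac23-\frac12q$ and $\frac5{12}$ are at least $\frac16(1+u)$. Hence $\frac23q-\frac12q^2+\frac5{12}w\ge\frac16(1+u)\chi=\frac q{6p}$, and
\[
\big(\tfrac23q+\tfrac5{12}w\big)|Z|^2+\tfrac12q^2\,\omega\cdot Z\ge\frac q{6p}|Z|^2-\frac12q^2|Z|T\ge-\frac38pq^3T^2.
\]
Bound $T^2$ by three times the sum of the squares of its three terms. Lemma \ref{Lem-Hardy} then gives
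\begin{align*}
\frac38\int pq^3T^2&\le\int w\Big(\frac98pq^3\big(w+\tfrac13\big)|S|^2+\frac{3q^3}{32p}|h|^2\Big)\\
&\le\int w\Big(\frac12pq|S|^2+\frac3{32}\chi^2(1-u^2)|h|^2\Big).
\end{align*}
In the last step we used $q^2(w+\frac13)\le q(\frac43-q)\le\frac49$ and $q^3/p=q^2(1-u^2)$. Altogether,
\begin{equation}\label{mid}
\int Q_3\ge\int\big(\tfrac14\rho q^2\big)'|h|^2+\int\chi w\big(a_1|S|^2+(1-2p\theta)\,S\cdot h-a_2|h|^2\big),
\end{equation}
where
\[
a_1=\frac u2(1+\theta)+p\Big(1-\frac\theta2\Big),\qquad
a_2=(1-u^2)\Big(\frac3{20}(1+u)+\frac3{32}(1-u)\Big).
\]

Since $(1+\theta)(1-\frac\theta2)\ge1$, we have $a_1\ge\sqrt{2up}=\sqrt{2\kappa/u}$. Also $|1-2p\theta|\le1$, and
\[
\frac1{\sqrt{2\kappa}}=\frac1{\tau^2}\sqrt{\frac{1+\tau^2}2}\le\frac{3+\tau^2}{4\tau^2}.
\]
Consequently
\[
a_1|S|^2+(1-2p\theta)\,S\cdot h\ge-\frac{|h|^2}{4a_1}\ge-\frac{3+\tau^2}{16\tau^2}\sqrt u\,|h|^2.
\]
Finally, $160a_2=(1-u^2)(39+9u)\le39+9u-39u^2\le40$, so $a_2\le\frac14\le\frac{\sqrt u}{4\tau}$. Inserting these two bounds in \eqref{mid} proves the lemma.
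\end{proof}

The weight in Lemma \ref{Lem-Q3} need not be positive pointwise, but its integral is. The last lemma shows that it can be redistributed at a cost allowed by Lemma \ref{Lem-Q1}.

\begin{Lem}\label{Lem-g}
There is a smooth function $g$ such that $0\le g\le\chi uw$ and
\begin{equation}\label{g}
g'+\kappa\Big(\big(\tfrac14\rho q^2\big)'-M\chi\sqrt u\,w\Big)=c_\e\chi\sqrt u\,w.
\end{equation}
\end{Lem}

\begin{proof}
Let $J(v)=\dfrac{2(2+v)}{3(1+v)^2}$. Then $\chi^2J(\sqrt u)=\int_u^1(1-v)v^{-1/2}dv$, so the $x$-derivative of this function is $\chi\sqrt u\,w$. Define
\[
M_*:=\frac1{4\tau^2J(\tau)},\qquad
g:=\kappa\Big(M_*\chi^2J(\sqrt u)-\frac14\rho q^2\Big)=\kappa\chi^2\Big(M_*J(\sqrt u)-\frac{\theta^2}{4u}\Big).
\]
Then \eqref{g} holds, because
\[
M_*-M=\frac{(1+\tau)\big(6(1+\tau)-(2+\tau)(3+\tau)\big)}{16\tau^2(2+\tau)}=\frac{1-\tau^2}{16\tau(2+\tau)}=\frac{c_\e}\kappa.
\]
For $v>0$, $J(v)$ decreases and $v^2J(v)$ increases. As $\sqrt u>\tau$, it follows that
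$\frac1{4u}\le M_*J(\sqrt u)\le\frac1{4\e}$. The lower bound gives $g\ge0$. The upper bound and $1/u\ge\theta/\e$ give
\[
g\le\frac\kappa{4\e}\chi^2(1-\theta^3)\le\frac{3\kappa}{4\e}\chi w\le\e\chi w\le\chi uw.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop}]
The function $H+g|h|^2$ vanishes at $\pm\infty$. By Lemmas \ref{Lem-id} and \ref{Lem-Q2},
\[
0=\int\big(H+g|h|^2\big)'\ge\int\big(Q_1+2g\,h\cdot h'\big)+\int\big(\kappa Q_3+g'|h|^2\big).
\]
Apply Lemma \ref{Lem-Q1} to the first integral, and Lemmas \ref{Lem-Q3} and \ref{Lem-g} to the second. This gives \eqref{apriori}.
\end{proof}

\section{Low frequencies}\label{S6}

The uniform stability of the inviscid shock is known from \cite{Majda}. We include the short verification.

\begin{Lem}\label{Lem-low}
The profile is a transversal connection, and $\Delta\ne0$ on $\mathcal P$.
\end{Lem}

\begin{proof}
At the upstream state, the linearization of \eqref{ode} has the positive eigenvalues $1-2\kappa$ and $1$. The unstable manifold is therefore open, and the connection is transversal.

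Take $\xi=(k,0,\dots,0)$, and write $U=(\rho,\mv)$ and $F^j$ for the Euler fluxes. Note that $c_+^2=2\e/(1+\e)>\e>\e^2$. For $\re\lambda>0$, let $\mathcal H$ be the space of vectors $dF^1(U_+)V(0)$, where $V$ decays at $+\infty$ and solves
\[
\lambda V+dF^1(U_+)V'+ik\,dF^2(U_+)V=0.
\]
By \eqref{Lax}, $\mathcal H$ is a hyperplane of $\mathbb C^{d+1}$, and no characteristic leaves the shock upstream. Thus $\Delta=\det(\mathcal H,\lambda[U]+ik[F^2])$, extended to $\re\lambda=0$ by continuity.

For $\re\lambda>0$ the equation
\begin{equation}\label{beta}
(\lambda+\e\beta)^2=c_+^2(\beta^2-k^2)
\end{equation}
has no imaginary root. By continuation from $k=0$, it has exactly one root with $\re\beta>0$. The row vector $L=(\lambda+2\e\beta,-\beta,-ik,0,\dots,0)$ satisfies $L\big(\lambda+\beta\,dF^1(U_+)+ik\,dF^2(U_+)\big)=0$. Hence $e^{-\beta x}L\,dF^1(U_+)V$ is constant, and $L$ annihilates $\mathcal H$. This persists in the limit $\re\lambda\to0$, where $\re\beta\ge0$ and still $L\ne0$.

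Since $[m_1]=0$ and $[p]=\e[\rho]$, the equation $\Delta=0$ is equivalent to
\begin{equation}\label{Lop}
\lambda^2+2\e\lambda\beta+\e k^2=0.
\end{equation}
Suppose that \eqref{Lop} holds at a point of $\mathcal P$. Then $\lambda\ne0$. Dividing by $\lambda$ and taking real parts shows that $\re\beta=0$. By \eqref{beta}, equation \eqref{Lop} can be written as $(c_+^2-\e^2)\beta^2=(c_+^2-\e)k^2$. As $\beta^2\le0$, this forces $\beta=k=0$. Then $\lambda=0$, a contradiction.
\end{proof}

\section{Time-asymptotic stability}\label{S7}

\begin{proof}[Proof of Theorem \ref{Thm}]
We may assume \eqref{normal}. We first check (S1)--(S5). The viscous flux is $\rho\p_j\uv=\p_j\mv-\uv\p_j\rho$, so the lower right block of $B^{jn}$ is $\delta_{jn}I$. In the unknowns $V=(\rho,\uv)$, the system has the form in (S1), with
\[
A^0=\begin{pmatrix}2\kappa&0\\0&\rho I\end{pmatrix},\qquad
A^j=\begin{pmatrix}2\kappa u_j&2\kappa\rho\,\E_j^T\\2\kappa\rho\,\E_j&\rho u_jI\end{pmatrix},\qquad
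\tilde b^{jn}=\rho\,\delta_{jn}I.
\]
In these unknowns the kernel of the viscosity symbol is spanned by $(1,0)$. This is not an eigenvector of $(A^0)^{-1}\sum\zeta_jA^j$ for $\zeta\ne0$, so (S2) holds. The characteristic speeds are $\uv\cdot\zeta$, with multiplicity $d-1$, and $\uv\cdot\zeta\pm\sqrt{2\kappa\rho}\,|\zeta|$. With $u>0$, \eqref{Lax} and the rotational invariance of \eqref{NS}, this gives (S3) and (S4). Lemma \ref{Lem-profile} gives (S5).

Suppose that $D(\xi,\lambda)=0$ at a point of $\mathcal P$, and let $(\phi,\psi)\ne0$ be the decaying solution from Lemma \ref{Lem-dual}. Multiplying \eqref{A4} by $\rho\bar\psi_j$ and integrating gives
\[
\int\rho\big(\re\Lambda\,|\psi_j|^2+|\psi_j'|^2\big)=0,
\]
so $\psi_j=0$ for $j\ge3$. By Proposition \ref{Prop}, $\delta=h=0$.

If $k\ne0$, then $\psi_1=\psi_2=0$ by \eqref{unk1}, and $\phi=0$ by \eqref{A2}. If $k=0$, then $\psi_1'=0$, so $\psi_1=0$. Equation \eqref{A1} then gives $\phi'=0$, so $\phi=0$. In this case $\psi_2$ solves \eqref{A4} and vanishes too. Both cases contradict $(\phi,\psi)\ne0$.

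Hence $D$ has no zero in $\mathcal P$. By Lemma \ref{Lem-known} a) and Lemma \ref{Lem-low}, it vanishes exactly to first order at the origin along every ray. This proves part 1). Part 2) follows from Lemma \ref{Lem-known} b), after undoing the scaling and the change of frame.
\end{proof}

\appendix

\section{The energy identity}\label{App}

We prove Lemma \ref{Lem-id} by differentiating the four terms in \eqref{H}.

1) Since $\Phi-b=X+N$,
\[
H_1'=\tfrac12uw\big(|\Phi|^2-|X+N|^2+|h'|^2\big)+\chi\big(b'\cdot(X+N)+b\cdot\Phi'+k^2y\cdot y'\big).
\]
By \eqref{unk2}, \eqref{e1} and $ikb=\Lambda h-uh'$,
\begin{align*}
b'\cdot(X+N)&=uX\cdot(X+N)+k^2y\cdot X+p\,h'\cdot(h'+ik\delta),\\
b\cdot\Phi'&=\nu\rho|b|^2+w\big((\nu+k^2)|h|^2-u\,h\cdot h'\big)+p\,s\cdot(\Lambda h-uh'),\\
k^2y\cdot y'&=(\nu\rho+w)|h'|^2-k^2y\cdot X.
\end{align*}

2) By \eqref{e4} and $(u-w)'=2w(p-u)$,
\[
\big(s\cdot z+\tfrac12(u-w)|s|^2\big)'=|z|^2+z\cdot h'-2w\,s\cdot z+s\cdot(\Lambda\omega+uh')+uw\,s\cdot h+w(w+p)|s|^2.
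\]
Moreover $(\chi p)'=pw(u+2\chi)$, and $\frac12(u+2\chi)(u-w)+\chi w=\frac12u(1+q)$. Thus
\[
H_2'=\chi p\big(|z|^2+z\cdot h'+s\cdot(\Lambda\omega+uh')\big)+puw\,s\cdot(z+\chi h)+pw\big(\tfrac12u(1+q)+\chi p\big)|s|^2.
\]

3) We use \eqref{e2}, \eqref{A3} and $(upq)'=uwp(q+2p)$. The two terms $\pm pqk^2\delta\cdot\phi$ cancel, and
\begin{align*}
H_3'={}&\nu\big(pq|\delta|^2+\tfrac12\rho q|k\phi|^2\big)+\tfrac12uwp(q+2p)|\delta|^2+upq\,\delta\cdot(wy-X)\\
&+pq\,(ik\delta)\cdot(ik\delta+z)+\tfrac12pw|k\phi|^2-\tfrac12qw\,(ik\phi)\cdot(h'+uh).
\end{align*}

4) The definition of $X$ gives $H_4'=\nu G|y|^2-uG\,y\cdot X+\frac12u(G'+wG)|y|^2$, where
\[
G'+wG=w\big(3pq+2p^2+w(u-2p)+\tfrac12w^2\big).
\]

In the sum, $\chi p\,s\cdot(\Lambda h-uh')$ and $\chi p\,s\cdot(\Lambda\omega+uh')$ combine to $(\nu+k^2)\chi p|s|^2$. Since $\chi-w=q$, the terms containing $X$ add up to
\[
u\big(\chi-\tfrac12w\big)|X|^2+uX\cdot(qN-pq\delta-Gy)=u\big(q+\tfrac12w\big)|X|^2-\tfrac12uw^2X\cdot y.
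\]
The terms in $y$ and $\delta$ with the factor $uwp$ are rearranged by
\[
-\tfrac12p|y+\delta|^2+\tfrac12(q+2p)|\delta|^2+q\,\delta\cdot y+\big(\tfrac32q+p\big)|y|^2
=\tfrac12p|\delta-y|^2+\tfrac12q|\delta+y|^2+q|y|^2.
\]
The remaining terms appear as they stand in $\nu E+Q_1+Q_2$. \qed

\end{document}
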